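\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\const}{\operatorname{const}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Functions of perturbed operators and mixtures of chords}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotesize

{\bf Abstract.} We reduce operator norm estimates for functions of perturbed self-adjoint operators to scalar positivity conditions, with no loss in the constants. A real function $f$ satisfies $\|f(A)-f(B)\|\le L\|A-B\|$ if and only if $L+yf'(x)$ is, on the strip $|y|<1$, a positive mixture of length measures on straight lines. In the same terms we treat differences of every order, the operator moduli of continuity of an arbitrary real continuous function, and Lipschitz estimates for unitary operators. These results follow from one theorem, which describes all inequalities $\sum f_j(a_jA+b_jK)\ge0$ valid for the pairs $(A,K)$ with numerical range in a given convex domain. Loewner's theorem is another special case. The key step is a description of the families of spectral measures of pencils $A+tK$.

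\medskip

\begin{center}
{\bf\large Fonctions d'op\'erateurs perturb\'es et m\'elanges de cordes}
\end{center}

\medskip

{\bf R\'esum\'e.} Nous ramenons les estimations en norme des fonctions d'op\'erateurs auto-adjoints perturb\'es \`a des conditions scalaires de positivit\'e, sans perte sur les constantes. Il en r\'esulte une description des fonctions lipschitziennes op\'eratorielles de tout ordre et une formule exacte pour les modules de continuit\'e op\'eratoriels.

\normalsize

\medskip

\begin{center}
{\bf\large Version fran\c caise abr\'eg\'ee}
\end{center}

\medskip

Appelons {\it m\'elange de cordes} d'un domaine convexe $D\subset\R^2$ toute superposition positive de mesures de longueur port\'ees par des droites. Le r\'esultat principal affirme que l'in\'egalit\'e $\sum f_j(a_jA+b_jK)\ge0$ a lieu pour tous les couples auto-adjoints dont l'image num\'erique ferm\'ee est dans $D$ si et seulement si $\sum f_j(a_jx+b_jy)$ est un m\'elange de cordes de $D$. Le cas d'une bande fournit, pour chaque fonction r\'eelle, la meilleure estimation de ses diff\'erences op\'eratorielles. Celui d'une demi-bande redonne le th\'eor\`eme de Loewner. La preuve repose sur la solution d'un probl\`eme spectral inverse pour les faisceaux $A+tK$.

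\begin{center}
------------------------------
\end{center}

\section{\bf Introduction}

A function $f$ on $\R$ is called {\it operator Lipschitz} if there is an $L$ such that
\begin{equation}\label{OL}
\|f(A)-f(B)\|\le L\|A-B\|
\end{equation}
for all self-adjoint $A$ and $B$. Farforovskaya \cite{F} discovered that the Lipschitz condition is too weak for this, and even $|x|$ fails \cite{K}. Peller \cite{Pe1} placed the class between two Besov spaces: on the circle, $B^1_{\infty1}$ is sufficient and $B^1_{11}$ is necessary. Aleksandrov and Peller \cite{AP1}, \cite{AP2} then found that there is no such gap on the H\"older--Zygmund scale. Put
$$
(\Delta^n_Kf)(A)=\sum_{j=0}^n(-1)^{n-j}\binom nj f(A+jK).
$$
They proved that for $0<\alpha<n$ every $f\in\Lambda_\alpha(\R)$ satisfies
\begin{equation}\label{H}
\|(\Delta^n_Kf)(A)\|\le\const\|K\|^\alpha .
\end{equation}

These theorems concern classes of functions. Behind them lie questions about an individual function. When does $f$ satisfy \eqref{OL}, or \eqref{H} with $\alpha=n$? What is the best bound for $\|(\Delta^n_Kf)(A)\|$ when $\|K\|\le\delta$? We refer to \cite{AP4} and to the survey \cite{AP5} for the work on these questions. The exact criteria that we know from the literature are themselves of an operator nature. For instance, \eqref{OL} holds if and only if the divided difference of $f$ is a Schur multiplier, that is, it factors through a Hilbert space.

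We answer these questions in scalar terms and with the exact constants. {\it A real function $f$ satisfies \eqref{OL} if and only if
\begin{equation}\label{X}
L+yf'(x)=h(y)+\int_\R g(x+ty,t)\,dt,\qquad x\in\R,\quad|y|<1,
\end{equation}
with $g\ge0$ and $h\ge0$.} Here $g$ and $h$ are allowed to be measures. The Lipschitz condition says only that the left-hand side is nonnegative. The operator Lipschitz condition says that, apart from the term $h$, it is the X-ray picture of a positive mass distribution in the plane.

For \eqref{H} with $\alpha=n$ one replaces the left-hand side of \eqref{X} by $L\pm y^nf^{(n)}(x)$. For the bound $\|(\Delta^n_Kf)(A)\|\le M$, $\|K\|\le\delta$, one replaces it by $M\pm(\Delta^n_yf)(x)$, $|y|<\delta$. On the circle, the operator Lipschitz seminorm is the least mass of a positive measure whose Fourier transform is prescribed on a cone.

All these statements come from the following principle (Theorem \ref{main}). We call a function on a convex domain $D\subset\R^2$ a {\it mixture of chords} if it is the density of a positive superposition of length measures on straight lines.

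{\it An inequality $\sum_jf_j(a_jA+b_jK)\ge0$ holds for all self-adjoint pairs $(A,K)$ whose closed joint numerical range lies in $D$ if and only if the function $\sum_jf_j(a_jx+b_jy)$ is a mixture of chords of $D$.}

In other words, every true inequality of this kind is a superposition of the trivial inequalities $g(aA+bK)\ge0$, $g\ge0$. To prove this we solve an inverse spectral problem in \S\,2. The principle is established in \S\,3 and applied to perturbation theory in \S\,4 and \S\,5. In \S\,6 we show that it also contains Loewner's theorem, and we obtain a sum of squares theorem for symmetrized polynomials. No double or multiple operator integrals are used.

Like the theorems of Bochner and Loewner, our criteria assert the existence of a positive measure. They are not size conditions of Besov type, but we show how the Besov conditions above follow from them. We do not treat normal operators or Schatten norms. Functions are real-valued; for a complex function one considers the real and imaginary parts, which changes the constants by a factor of at most $2$. Operators are bounded. Recall that \eqref{OL} extends from bounded to unbounded operators with the same $L$, see \cite{AP5}.

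\section{\bf Spectral measures of operator pencils}

Put $\ell_\theta(x,y)=x\cos\theta+y\sin\theta$, $\theta\in\R/2\pi\Z$. A {\it ridge function} is a function of the form $g\circ\ell_\theta$. The powers $\ell_\theta^n$ span the homogeneous polynomials of degree $n$, so every polynomial is a finite sum of ridge polynomials.

Let $A$ and $K$ be self-adjoint. We define $p(A,K)$ for polynomials $p$ by linearity, sending $x^jy^k$ to the mean of all words with $j$ letters $A$ and $k$ letters $K$. Thus $(ax+by)^n$ goes to $(aA+bK)^n$ for all complex $a$ and $b$. Let $W(A,K)$ be the closure of the set of points $\big((Au,u),(Ku,u)\big)$, $\|u\|=1$. It is compact and convex. For a compact convex set $Q$,
\begin{equation}\label{W}
W(A,K)\subset Q\quad\Longleftrightarrow\quad
\operatorname{spec}\ell_\theta(A,K)\subset\ell_\theta(Q)\ \text{ for all }\theta .
\end{equation}
We denote by $\cC_Q$ the cone of finite sums of ridge polynomials each of which is nonnegative on $Q$.

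\begin{thm}\label{real}
Let $Q\subset\R^2$ be a nonempty compact convex set. Let $\Phi$ be a linear functional on $\R[x,y]$ such that $\Phi(1)=1$ and $\Phi\ge0$ on $\cC_Q$. Then there exist self-adjoint operators $A$, $K$ and a unit vector $u$ such that $W(A,K)\subset Q$ and
$$
\Phi(p)=\big(p(A,K)u,u\big),\qquad p\in\R[x,y].
$$
\end{thm}

\begin{proof}
Put $I_\theta=\ell_\theta(Q)$. The functional $g\mapsto\Phi(g\circ\ell_\theta)$ is nonnegative on the polynomials that are nonnegative on $I_\theta$. Hence it is given by a probability measure $\mu_\theta$ on $I_\theta$. The moments of $\mu_\theta$ are continuous in $\theta$, so $\theta\mapsto\mu_\theta$ is weakly continuous. Consider the compactly supported probability measure
$$
d\mu(\theta,s)=d\mu_\theta(s)\,\frac{d\theta}{2\pi}.
$$
It is invariant under the involution $(\theta,s)\mapsto(\theta+\pi,-s)$.

Let $\zeta=e^{2i\theta}$ and $w=2e^{i\theta}s$. Both functions are invariant under the involution, and $w\bar\zeta=\bar w$. Extend $\Phi$ to complex polynomials and write $z=x+iy$. Since $2e^{i\theta}\ell_\theta=z+\zeta\bar z$, the integral
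$$
\int w^j\,d\mu_\theta=\Phi\big((z+\zeta\bar z)^j\big)
$$
is an analytic polynomial in $\zeta$. Therefore
\begin{equation}\label{ort}
\int\zeta^kw^j\,d\mu=0,\qquad k\ge1,\quad j\ge0.
\end{equation}
Let $\cM$ be the closed span in $L^2(\mu)$ of the functions $\zeta^kw^j$, $k,j\ge0$, and let
$$
H=\cM\ominus\zeta\cM .
$$
By \eqref{ort}, the constant function $u=1$ belongs to $H$. Define a bounded operator on $H$ by $Th=P_H(wh)$, and write $T=A+iK$ with $A$ and $K$ self-adjoint.

For $h\in H$ and $g\in\cM$, the identity $w\bar\zeta=\bar w$ gives
$$
(wh,\zeta g)=(h,wg).
$$
If $g\in\zeta\cM$, the right-hand side is zero. If $g\in H$, it equals $(h,Tg)=(\zeta T^*h,\zeta g)$. Since $wh\in\cM=H\oplus\zeta H\oplus\zeta^2\cM$, we obtain
\begin{equation}\label{AY}
wh=Th+\zeta\,T^*h,\qquad\text{that is,}\qquad sh=\cos\theta\cdot Ah+\sin\theta\cdot Kh .
\end{equation}

Next, $e^{ik\theta}H\perp H$ for every integer $k\ne0$. For even $k$ this follows from the definition of $H$. For odd $k$ it follows from the involution, which fixes the elements of $\cM$ and changes the sign of $e^{ik\theta}$. Consequently, the map $J$ that sends an $H$-valued trigonometric polynomial $\sum e^{ik\theta}h_k$ to the same sum computed in $L^2(\mu)$ is isometric for the norm of $L^2(d\theta/2\pi;H)$.

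Put $M(\theta)=\ell_\theta(A,K)$. By \eqref{AY}, $J(MF)=s\,JF$ for every such polynomial $F$. Hence for $h\in H$,
\begin{equation}\label{G}
\int\big(G(\theta,M(\theta))h,h\big)\frac{d\theta}{2\pi}=\int G(\theta,s)\,|h|^2\,d\mu
\end{equation}
whenever $G(\theta,s)=e^{ik\theta}s^j$. By the Stone--Weierstrass theorem, \eqref{G} holds for all continuous $G$.

Take $G(\theta,s)=\operatorname{dist}(s,I_\theta)$. The right-hand side of \eqref{G} vanishes, and the integrand on the left is continuous and nonnegative. So $\operatorname{spec}M(\theta)\subset I_\theta$ for all $\theta$, and $W(A,K)\subset Q$ by \eqref{W}.

Finally, take $h=u$ and $G=e^{ik\theta}s^j$. We see that the continuous functions $(M(\theta)^ju,u)$ and $\Phi(\ell_\theta^j)$ have the same Fourier coefficients. Thus the required formula holds for ridge polynomials, and hence for all polynomials.
\end{proof}

This gives the solution of the inverse problem for pencils.

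\begin{thm}\label{inv}
Let $\mu_t$, $t\in\R$, be probability measures on $\R$, and let $a,b\ge0$. The following are equivalent:

{\rm(i)} there are self-adjoint operators $A$, $K$ with $\|A\|\le a$, $\|K\|\le b$, and a unit vector $u$, such that $\mu_t$ is the spectral measure of $A+tK$ at $u$ for every $t$;

{\rm(ii)} each $\mu_t$ is supported in $\{s:|s|\le a+b|t|\}$, and for every $n$ the moment $\int s^n\,d\mu_t(s)$ is a polynomial in $t$ of degree at most $n$.
\end{thm}

\begin{proof}
If (i) holds, the moments equal $((A+tK)^nu,u)$, and (ii) follows.

Assume (ii). Comparing the coefficients of the powers of $t$, we see that there is a unique linear functional $\Phi$ with $\Phi((x+ty)^n)=\int s^n\,d\mu_t$ for all $n$ and $t$. Let $Q=[-a,a]\times[-b,b]$. If a polynomial $g(x+ty)$ is nonnegative on $Q$, then $\Phi(g(x+ty))=\int g\,d\mu_t\ge0$. If $g(y)\ge0$ on $Q$ and $\e>0$, then $g(y+x/t)+\e\ge0$ on $Q$ for large $t$, and passing to the limit gives $\Phi(g(y))\ge0$. So Theorem \ref{real} applies. It yields (i), because compactly supported measures are determined by their moments.
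\end{proof}

Let us indicate the closest earlier work. For $K=(\,\cdot\,,u)u$ the measures $\mu_t$ are the classical Aleksandrov--Clark measures. The moment condition in (ii) is the Helgason--Ludwig condition from the theory of the Radon transform. The functionals $p\mapsto(p(A,K)u,u)$ are the Wigner distributions studied in \cite{SW}, and Theorem \ref{real} characterizes them for two operators.

A finite-dimensional relative of Theorem \ref{inv} is the Helton--Vinnikov theorem \cite{HV} on the polynomials $\det(s-A-tK)$. Our construction is akin to the proof of its Hermitian version by spectral factorization in \cite{GKVW}. A complex-analytic relative is the Nevanlinna representation of Pick functions of two variables \cite{ATY}. The first identity in \eqref{AY} is the computation that underlies the Agler--Young model of $\Gamma$-isometries \cite{AY}.

\section{\bf Order estimates for self-adjoint operators}

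We use the Weyl calculus \cite{An},
$$
\f(A,K)=\frac1{4\pi^2}\iint\hat\f(a,b)\,e^{i(aA+bK)}\,da\,db .
$$
By the Paley--Wiener theorem, this operator-valued distribution is supported in $W(A,K)$. So $\f(A,K)$ is defined for $\f$ smooth near $W(A,K)$. On polynomials it agrees with the calculus of \S\,2, and hence $(g\circ\ell_\theta)(A,K)=g(\ell_\theta(A,K))$ for smooth $g$. If $N$ is a bounded open neighborhood of a compact convex set $Q$, then multiplication by a cutoff function shows that
\begin{equation}\label{C3}
\|\f(A,K)\|\le c(Q,N)\,\|\f\|_{C^3(N)}\qquad\text{whenever }W(A,K)\subset Q.
\end{equation}

Let $D\subset\R^2$ be a nonempty open convex set, possibly unbounded. We call a real function $\f$ on $D$ {\it admissible} if it is a finite sum $\f_0+\sum g_j\circ\ell_{\theta_j}$, where $\f_0\in C^\infty(D)$ and the $g_j$ are continuous. For $W(A,K)\subset D$ we put
$$
\f(A,K)=\f_0(A,K)+\sum g_j\big(\ell_{\theta_j}(A,K)\big).
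$$
Let $\rho_\e\ge0$ be a radial mollifier supported in the disk of radius $\e$, and let $r_\e(s)=\int\rho_\e(s,y)\,dy$. Since $(g\circ\ell_\theta)*\rho_\e=(g*r_\e)\circ\ell_\theta$, we have
\begin{equation}\label{mol}
(\f*\rho_\e)(A,K)=\iint\f(A-xI,K-yI)\,\rho_\e(x,y)\,dx\,dy
\end{equation}
when $\e$ is less than the distance from $W(A,K)$ to the complement of $D$. This operator tends to $\f(A,K)$ in norm as $\e\to0$. In particular, $\f(A,K)$ does not depend on the decomposition of $\f$.

The lines that meet $D$ are parametrized by the open set $D^*=\{(\theta,s):s\in\ell_\theta(D)\}$. For $\psi\in C_c^\infty(D)$, let $(\cR\psi)(\theta,s)$ be the integral of $\psi$ over the line $\ell_\theta=s$ with respect to length. Then $\cR\psi$ is continuous and has compact support in $D^*$.

A distribution $\f$ on $D$ is a {\it mixture of chords} if there is a positive Radon measure $\sigma$ on $D^*$ such that
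\begin{equation}\label{mix}
\langle\f,\psi\rangle=\int\cR\psi\,d\sigma,\qquad\psi\in C_c^\infty(D).
\end{equation}
In this case we say that $\sigma$ represents $\f$. The following is our main result.

\begin{thm}\label{main}
Let $\f$ be an admissible function on an open convex set $D\subset\R^2$. Then $\f(A,K)\ge0$ for all self-adjoint $A$ and $K$ with $W(A,K)\subset D$ if and only if $\f$ is a mixture of chords of $D$.
\end{thm}

We need two lemmas.

\begin{lem}\label{cl}
Let $\sigma_k$ be positive Radon measures on $D^*$ such that $\int\cR\psi\,d\sigma_k\to\langle\f,\psi\rangle$ for every $\psi\in C^\infty_c(D)$. Then the $\sigma_k$ are uniformly bounded on each compact subset of $D^*$, and a subsequence converges vaguely to a measure that represents $\f$. In particular, the convex cone of mixtures of chords is closed under limits of sequences of distributions.
\end{lem}

\begin{proof}
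Every point of $D^*$ has a neighborhood on which $\cR\psi\ge1$ for some nonnegative $\psi\in C_c^\infty(D)$. This gives the uniform bounds, and hence a vaguely convergent subsequence. We can pass to the limit in $\int\cR\psi\,d\sigma_k$ because $\cR\psi\in C_c(D^*)$.
\end{proof}

\begin{lem}\label{pol}
Let $Q$ be a nonempty compact convex set. Let $p$ be a real polynomial such that $p(A,K)\ge0$ whenever $W(A,K)\subset Q$. Then $p+\e\in\cC_Q$ for every $\e>0$.
\end{lem}

\begin{proof}
Put $S(q)=\inf\{c\in\R:c-q\in\cC_Q\}$. The infimum is taken over a nonempty set, since $q$ is a sum of ridge polynomials and each of them is bounded on $Q$. Also $S(q)\ge\max_Qq$. Thus $S$ is a finite sublinear functional, and $S(\pm1)=\pm1$.

By the Hahn--Banach theorem, there is a linear functional $\Phi\le S$ with $\Phi(-p)=S(-p)$. Then $\Phi(1)=1$. For $q\in\cC_Q$ we have $S(-q)\le0$, so $\Phi(q)\ge0$. By Theorem \ref{real}, $\Phi(p)=(p(A,K)u,u)\ge0$. Hence $S(-p)\le0$, which is the assertion.
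\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\sigma$ represents $\f$ and that $W(A,K)\subset D$. For small $\e$ and for $(x,y)$ in a small neighborhood of $W(A,K)$, formula \eqref{mix} gives
$$
(\f*\rho_\e)(x,y)=\int r_\e\big(\ell_\theta(x,y)-s\big)\,d\sigma(\theta,s).
$$
Only a compact subset of $D^*$ contributes, so the integral converges in $C^3$ on this neighborhood. Therefore
$$
(\f*\rho_\e)(A,K)=\int r_\e\big(\ell_\theta(A,K)-sI\big)\,d\sigma(\theta,s)\ge0.
$$
Letting $\e\to0$, we obtain $\f(A,K)\ge0$.

Conversely, suppose that the operator inequality holds. Choose increasing compact convex sets $Q_k\subset D$ whose interiors cover $D$, and fix $k$. For small $\e$, the function $\f*\rho_\e$ is smooth near $Q_k$ and differs from $\f$ by at most $1/k$ on $Q_k$. By \eqref{mol}, $(\f*\rho_\e)(A,K)\ge0$ whenever $W(A,K)\subset Q_k$.

Approximate $\f*\rho_\e$ by a polynomial in $C^3$ near $Q_k$, and add a small constant. By \eqref{C3}, we obtain a polynomial $p_k$ that satisfies the hypothesis of Lemma \ref{pol} for $Q_k$ and differs from $\f$ by at most $2/k$ on $Q_k$. Thus
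$$
p_k+\frac1k=\sum_jg_j\circ\ell_{\theta_j},\qquad g_j\ge0\ \text{ on }\ \ell_{\theta_j}(Q_k).
$$
Let $\sigma_k$ be the sum of the measures $g_j(s)\,ds$ placed on the segments $\{\theta_j\}\times\ell_{\theta_j}(Q_k)$. For $\psi$ supported in $Q_k$, Fubini's theorem gives $\int\cR\psi\,d\sigma_k=\iint(p_k+1/k)\psi\,dx\,dy$. This tends to $\langle\f,\psi\rangle$ as $k\to\infty$, and Lemma \ref{cl} completes the proof.
\end{proof}

For traces of functions of a pair of matrices, a different reduction to positive measures in the plane was found by Hein\"avaara \cite{Hei}.

\section{\bf Norm estimates for self-adjoint operators}

Let $\Sigma_\delta=\R\times(-\delta,\delta)$. The inclusion $W(A,K)\subset\Sigma_\delta$ means that $\|K\|<\delta$. A line is either horizontal or has the form $x+ty=s$. Hence $\f$ is a mixture of chords of $\Sigma_\delta$ if and only if there are positive measures $h$ on $(-\delta,\delta)$ and $g$ on $\R^2$ such that
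\begin{equation}\label{hg}
\langle\f,\psi\rangle=\int\Big(\int\psi(x,y)\,dx\Big)dh(y)+\int\Big(\int\psi(s-ty,y)\,dy\Big)dg(s,t)
\end{equation}
for all $\psi\in C_c^\infty(\Sigma_\delta)$, with absolutely convergent integrals. This is the meaning of \eqref{X}.

In this section $f$ is a real continuous function on $\R$, and its derivatives are distributions. We first state the result for differences of order one.

\begin{thm}\label{ol}
The inequality $\|f(A)-f(B)\|\le L\|A-B\|$ holds for all self-adjoint $A$ and $B$ if and only if $L+yf'(x)$ is a mixture of chords of $\Sigma_1$.
\end{thm}

By \cite{Pe3}, the operator Lipschitz functions form the maximal class for the Lifshits--Krein trace formula. So Theorem \ref{ol} describes that class too.

\begin{thm}\label{oln}
Let $n\ge1$. The inequality $\|(\Delta_K^nf)(A)\|\le L\|K\|^n$ holds for all self-adjoint $A$ and $K$ if and only if both distributions $L\pm y^nf^{(n)}(x)$ are mixtures of chords of $\Sigma_1$.
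\end{thm}

\begin{proof}[Proof of Theorems \ref{ol} and \ref{oln}]
For odd $n$ the reflection $y\mapsto-y$ interchanges the two signs. It is therefore enough to prove Theorem \ref{oln}.

Each of the two properties of $f$ is preserved by translations, convex combinations and locally uniform limits. For the second property this follows from Lemma \ref{cl}. So each property holds for $f$ if and only if it holds for all $f*r_\e$, and we may assume that $f\in C^\infty$.

Then $t\mapsto f(x+ty)$ is a smooth curve in $C^\infty(\R^2)$. Hence $F(t)=f(A+tK)$ is smooth in norm, and $F^{(n)}(0)$ is the value of the function $y^nf^{(n)}(x)$ at $(A,K)$. By Theorem \ref{main} and homogeneity in $K$, the second property means that
$$
\|F^{(n)}(0)\|\le L\|K\|^n\qquad\text{for all $A$ and $K$}.
$$
Since $A$ can be replaced by $A+tK$, this is equivalent to the same bound for $F^{(n)}(t)$ at every $t$. The theorem now follows from the formulas
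$$
F^{(n)}(0)=\lim_{t\to0}t^{-n}(\Delta^n_{tK}f)(A),\qquad
(\Delta^n_Kf)(A)=\int_{[0,1]^n}F^{(n)}(t_1+\dots+t_n)\,dt .\qedhere
$$
\end{proof}

For example, let $f$ have exponential type at most $1$, and let $|f|\le1$ on $\R$. The Riesz--Boas interpolation formula gives, for $|y|\le1$,
$$
1+yf'(x)=\sum_{k\in\Z}\frac4{\pi^2(2k+1)^2}\Big(1+(-1)^kf\big(x+(k+\tfrac12)\pi y\big)\Big).
$$
Every term is a nonnegative ridge function. This is the mixture behind the sharp operator Bernstein inequality of \cite{AP3}.

We turn to the operator moduli of continuity
$$
\Omega_{n,f}(\delta)=\sup\big\{\|(\Delta_K^nf)(A)\|:\ A=A^*,\ K=K^*,\ \|K\|\le\delta\big\}.
$$

\begin{thm}\label{mod}
Let $n\ge1$ and $\delta>0$. Then $\Omega_{n,f}(\delta)$ is the least $M$ for which both functions $M\pm(\Delta^n_yf)(x)$ are mixtures of chords of $\Sigma_\delta$. It is infinite if there is no such $M$. Moreover,
$$
\Omega_{n,f}(\delta)=\sup\Big|\sum_{j=0}^n(-1)^{n-j}\binom nj\int f\,d\mu_j\Big|,
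$$
where the supremum is over the families $\{\mu_t\}$ that satisfy condition {\rm(ii)} of Theorem {\rm\ref{inv}} with $b=\delta$ and some $a$.
\end{thm}

\begin{proof}
The operator $(\Delta^n_{rK}f)(A)$ is norm continuous in $r$. So the supremum defining $\Omega_{n,f}(\delta)$ may be taken over $\|K\|<\delta$. The functions $M\pm(\Delta^n_yf)(x)$ are admissible, and their values at $(A,K)$ are $MI\pm(\Delta^n_Kf)(A)$. The first assertion thus follows from Theorem \ref{main}. The second follows from Theorem \ref{inv}, because the norm of a self-adjoint operator equals its numerical radius.
\end{proof}

So every upper estimate can be certified by positive measures on lines, and every lower estimate by families of probability measures on $\R$.

Let us exhibit the certificate for the Aleksandrov--Peller theorem \eqref{H}, following the dyadic scheme of their proof. For $f\in\Lambda_\alpha(\R)$, $0<\alpha<n$, the Littlewood--Paley decomposition gives $\Delta_y^nf=\sum_{k\in\Z}\Delta^n_yf_k$. Here $f_k$ is real, has exponential type at most $2^{k+1}$, and satisfies $\|f_k\|_\infty\le\const 2^{-k\alpha}$. Take a real Schwartz function $V$ with $\hat V=1$ on $[-1,1]$, and put
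$$
a_k=2^{k+1}\delta,\qquad v_k(t)=\sum_{j=0}^n(-1)^{n-j}\binom nj a_kV\big(a_k(j-t)\big).
$$
Then $\|v_k\|_1\le\const\min\{1,a_k^n\}$. For $|y|<\delta$ the function $t\mapsto f_k(x+ty)$ has type less than $a_k$, so $(\Delta^n_yf_k)(x)=\int v_k(t)f_k(x+ty)\,dt$. Consequently the nonnegative functions
$$
g_\pm(s,t)=\sum_k\big(|v_k(t)|\,\|f_k\|_\infty\pm v_k(t)f_k(s)\big)
$$
satisfy
$$
\int g_\pm(x+ty,t)\,dt=M\pm(\Delta^n_yf)(x),\qquad M=\sum_k\|v_k\|_1\|f_k\|_\infty\le\const\delta^\alpha .
$$
The same construction gives $M\le\const\delta^n\sum_k2^{kn}\|f_k\|_\infty$. This is the sufficient condition $B^n_{\infty1}$ of \cite{Pe2}.

\section{\bf Norm estimates for unitary operators}

On the circle the criterion becomes an extension problem for positive definite functions on $\Z\times\R$.

\begin{thm}\label{un}
Let $f$ be a real continuous function on $\T$, and let $L\ge0$. The following are equivalent:

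{\rm(i)} $\|f(U)-f(V)\|\le L\|U-V\|$ for all unitary $U$ and $V$;

{\rm(ii)} the function $\tilde f(x)=f(e^{ix})$ satisfies \eqref{OL} with the constant $L$;

{\rm(iii)} there is a positive measure $\nu$ on $\T\times\R$ with $\|\nu\|\le L$ such that
\begin{equation}\label{nu}
\int\bar\zeta^{\,m}e^{i\tau t}\,d\nu(\zeta,t)=i\tau\hat f(m)\qquad\text{for }\ m\in\Z\setminus\{0\},\quad|\tau|\le|m| .
\end{equation}
\end{thm}

\begin{proof}
The implication (i)$\Rightarrow$(ii) follows from $\|e^{iA}-e^{iB}\|\le\|A-B\|$.

(ii)$\Rightarrow$(iii). By Theorem \ref{ol}, the bounded function $\f=L+y\tilde f'(x)$ is represented by a measure $\sigma$. The images of $\sigma$ under the shifts $x\mapsto x+2\pi k$ also represent $\f$. By Lemma \ref{cl}, they are uniformly bounded on compact sets, and their Ces\`aro means have a vague limit point that represents $\f$. This limit is shift invariant. So we may assume that the measure $g$ in \eqref{hg} is $2\pi$-periodic in $s$.

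Let $\nu$ be the image under $(s,t)\mapsto(e^{is},t)$ of the restriction of $g/2\pi$ to $[0,2\pi)\times\R$. Choose a nonnegative $\chi\in C_c^\infty(\R)$ with $\sum_k\chi(x+2\pi k)=1/2\pi$. We apply \eqref{hg} to
$$
\psi(x,y)=\chi(x)e^{-imx}\eta(y),\qquad\eta\in C_c^\infty(-1,1).
$$
For $m=0$ and $\eta\ge0$ we get $L\int\eta\,dy=\int\eta\,dh+\|\nu\|\int\eta\,dy$, so $\|\nu\|\le L$. For $m\ne0$ the term with $h$ vanishes, and
$$
\int imy\hat f(m)\,\eta(y)\,dy=\int\Big(\int\bar\zeta^{\,m}e^{imyt}\,d\nu(\zeta,t)\Big)\eta(y)\,dy .
$$
The inner integral is continuous in $y$, and we obtain \eqref{nu} with $\tau=my$.

(iii)$\Rightarrow$(i). Let $U$ be unitary, and let $K$ be a self-adjoint contraction with finite spectrum. For $m\ne0$, the function $E_m(t)=(e^{itK}U)^m$ is a finite sum of exponentials $e^{i\tau t}$, $|\tau|\le|m|$, with operator coefficients. By \eqref{nu},
$$
\int\bar\zeta^{\,m}E_m(t)\,d\nu(\zeta,t)=\hat f(m)E_m'(0).
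$$
If $F_N$ is the Fej\'er kernel, it follows that
$$
0\le\int F_N\big(\bar\zeta e^{itK}U\big)\,d\nu(\zeta,t)=\|\nu\|I+\frac d{dt}(f*F_N)(e^{itK}U)\Big|_{t=0}.
$$
The same holds for $-K$, so the derivative has norm at most $L$. We integrate in $t$, let $N\to\infty$, and approximate an arbitrary self-adjoint operator by operators with finite spectrum. This gives
$$
\|f(e^{iK}U)-f(U)\|\le L\|K\|\qquad\text{for all self-adjoint }K.
$$

Now let $X$ be self-adjoint. For small $t$ we can write $e^{itX}Ue^{-itX}=e^{iK_t}U$, where $\|K_t\|=|t|\,\|XU-UX\|+o(t)$. Since $f(e^{itX}Ue^{-itX})=e^{itX}f(U)e^{-itX}$, letting $t\to0$ yields
$$
\|Xf(U)-f(U)X\|\le L\|XU-UX\|.
$$
To obtain (i), apply this to $U\oplus V$ and to the operator $X$ that interchanges the two summands.
\end{proof}

The equivalence of (i) and (ii) was known at least up to a constant factor, see \cite{AP4}. The new statement is (iii).

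Peller's necessary condition was derived in \cite{Pe1} from the trace class criterion for Hankel operators. It follows from (iii) without using the positivity of $\nu$. Let $W_k$, $k\ge1$, be the Littlewood--Paley kernels on $\T$, which are bounded in $L^1$ and have spectrum in $2^{k-1}\le|m|\le2^{k+1}$. Take a Schwartz function $\beta$ with spectrum in $[-\frac12,\frac12]$ such that $\beta(0)=0$ and $\beta'(0)=1$. By \eqref{nu},
$$
2^k(f*W_k)(\xi)=\int W_k(\xi\bar\zeta)\,\beta(2^kt)\,d\nu(\zeta,t).
$$
Since $\sup_t\sum_k|\beta(2^kt)|<\infty$, we get $\sum_k2^k\|f*W_k\|_1\le\const L$, that is, $f\in B^1_{11}$. Thus the necessary Besov condition discards the sign of the measure, while the sufficient one secures the sign by adding a measure independent of the position on the circle.

\section{\bf Other convex domains}

When the symbol has enough symmetry, its mixtures can be found explicitly. We first consider the half-strip $D=(-1,1)\times(0,\infty)$.

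\begin{thm}\label{low}
Let $\gamma>0$, and let $v$ be a real smooth function on $(-1,1)$. The function $\f(x,y)=y^\gamma v(x)$ satisfies $\f(A,K)\ge0$ for all self-adjoint $A$ with $\|A\|<1$ and all invertible $K\ge0$ if and only if
$$
v(x)=\int_{[-1,1]}\frac{d\kappa(\lambda)}{(1-\lambda x)^{\gamma+1}}
$$
for a finite positive measure $\kappa$.
\end{thm}

\begin{proof}
By Theorem \ref{main}, we have to decide when $\f$ is a mixture of chords of $D$. On nonvertical lines we replace length by the proportional measure $dx$. If $v$ has the stated form, the lines $y=c(1-\lambda x)$, $c>0$, taken with the weight $c^\gamma\,dc\,d\kappa(\lambda)$, represent $\f$.

Conversely, let $\sigma$ represent $\f$. Then \eqref{mix} is an equality of measures on $D$, so it holds for all nonnegative Borel functions $\psi$. For $0<\e<\gamma$ put
$$
w_\e(y)=\tfrac\e2\,y^{-\gamma-1}e^{-\e|\log y|},\qquad\text{so that}\qquad\int_0^\infty y^\gamma w_\e(y)\,dy=1.
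$$
Take $\psi=\chi(x)w_\e(y)$, where $\chi\ge0$ is bounded and has compact support in $(-1,1)$. The left-hand side of \eqref{mix} is $\int\chi v\,dx<\infty$. On the other hand, $w_\e$ is not integrable near $0$. Hence $\sigma$ gives no mass to the lines that cross the segment $(-1,1)\times\{0\}$, the vertical lines included. The remaining lines have the form $y=c(1-\lambda x)$ with $c>0$ and $|\lambda|\le1$, and
$$
v(x)=\int w_\e\big(c(1-\lambda x)\big)\,d\sigma(c,\lambda)\qquad\text{for almost all }x.
$$

The ratio of $w_\e(c)(1-\lambda x)^{-\gamma-1}$ to $w_\e(c(1-\lambda x))$ lies between $(1-|x|)^{\e}$ and $(1-|x|)^{-\e}$. Let $\kappa_\e$ be the image of $w_\e(c)\,d\sigma(c,\lambda)$ under $(c,\lambda)\mapsto\lambda$. Then
$$
(1-|x|)^\e v(x)\le\int\frac{d\kappa_\e(\lambda)}{(1-\lambda x)^{\gamma+1}}\le(1-|x|)^{-\e}v(x)
$$
almost everywhere. So $\kappa_\e$ is finite, and by continuity the inequalities hold everywhere. In particular, $\|\kappa_\e\|=v(0)$. Any weak limit point of $\kappa_\e$ as $\e\to0$ is the required measure.
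\end{proof}

For $\gamma=n$ and $v=f^{(n)}$, the operator $\f(A,K)$ is the $n$th derivative of $f(A+tK)$ at $t=0$. Thus $\gamma=1$ gives Loewner's theorem \cite{L} for smooth functions, to which the general case reduces by mollification. The other integer values give its known higher order versions, see \cite{FHR}.

Next we take $D=\R^2$.

\begin{thm}\label{sos}
A real polynomial $p$ satisfies $p(A,K)\ge0$ for all self-adjoint $A$ and $K$ if and only if it is a finite sum $\sum_jq_j(a_jx+b_jy)^2$, where $a_j,b_j\in\R$ and the $q_j$ are real polynomials in one variable.
\end{thm}

\begin{proof}
Only necessity requires proof. Let $d=\deg p$. By Theorem \ref{main}, $p$ is represented by a measure $\sigma$, which we may take invariant under $(\theta,s)\mapsto(\theta+\pi,-s)$. Testing \eqref{mix} on dilates of a bump function gives
$$
\sigma\{|s|\le R\}=O(R^{d+1}),\qquad R\to\infty .
$$
Hence \eqref{mix} extends to Schwartz functions $\psi$.

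Let $a(\theta)\ge0$ be smooth, and let $b$ satisfy $\hat b\in C_c^\infty(\R\setminus\{0\})$. By the Fourier slice theorem,
$$
a(\theta)b(s)+a(\theta+\pi)b(-s)=(\cR\psi)(\theta,s)
$$
for some $\psi$ with $\hat\psi\in C_c^\infty(\R^2\setminus\{0\})$. Therefore $\int a(\theta)b(s)\,d\sigma=\frac12\langle p,\psi\rangle=0$. So the projection of $a\,d\sigma$ to the $s$-axis has Fourier transform supported at the origin. It thus has a nonnegative polynomial density $g_a$, and the growth estimate shows that $\deg g_a\le d$.

Take a smooth partition of unity $\{a_j\}$ on the circle and points $\theta_j\in\operatorname{supp}a_j$. As the diameters of the supports tend to $0$, the sums $\sum_jg_{a_j}\circ\ell_{\theta_j}$ tend to $p$ as distributions, because $\cR\psi$ is uniformly continuous for $\psi\in C_c^\infty(\R^2)$. Hence they converge in the finite-dimensional space of polynomials of degree at most $d$.

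In this space the cone generated by the nonnegative ridge polynomials is closed. Indeed, it is generated by the compact set of those whose integral over the unit disk is $1$. So $p$ belongs to this cone. It remains to write each nonnegative polynomial in one variable as a sum of two squares.
\end{proof}

By Helton's theorem \cite{He}, such a $p(A,K)$ is a sum of Hermitian squares of noncommutative polynomials. Theorem \ref{sos} shows that each square can be taken to involve a single operator $aA+bK$.

Finally, the principle applies to operators that are not self-adjoint.

\begin{cor}
Let $F$ be holomorphic on an open convex set $D\subset\mathbb C$. Then $\operatorname{Re}F(T)\ge0$ for every operator $T$ whose closed numerical range lies in $D$ if and only if $\operatorname{Re}F$ is a mixture of chords of $D$.
\end{cor}

\begin{proof}
Write $T=A+iK$. The Weyl calculus sends $(x+iy)^n$ to $T^n$. By Runge's theorem, it sends $F$ to $F(T)$, and hence $\operatorname{Re}F$ to $\operatorname{Re}F(T)$. Now apply Theorem \ref{main}.
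\end{proof}

\end{document}
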